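\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Pb{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cU{\mathcal{U}}
\def\eps{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\texit}{t_{\mathrm{exit}}}
\newcommand{\tv}[1]{\left\|#1\right\|_{\mathrm{TV}}}

\begin{document}

\title{Sharp quenched exit and mixing times\\ for random walk on dynamical percolation}
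\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A walker moves along the open edges of the torus $\Z_n^d$ while each edge is resampled at rate $\mu$, to be open with probability $p$. For every $p>p_c$ and every initial configuration, we show that the walk from a given vertex mixes in time $O(n^2+1/\mu)$, even conditionally on the environment. This proves a conjecture of Peres, Stauffer and Steif. When the starting vertex may depend on the environment, the quenched exit and mixing times have order $n^2+(\log n)/\mu$. For all $p>0$ we bound both by $O(n^2/(p\mu))$, which removes the logarithm from the exit time bound of Peres, Sousi and Steif and gives the correct quenched mixing time for $p<p_c$.

\medskip\noindent
\emph{Keywords and phrases.} Dynamical percolation, random walk, exit times, mixing times.\\
MSC 2020 \emph{subject classifications.} Primary 60K35, 60K37.
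\end{abstract}

\section{Introduction}

This paper determines the order of the quenched exit and mixing times of random walk on supercritical dynamical percolation. Let $n\ge3$, let $E$ be the edge set of $\Z_n^d$ and let $0<\mu\le1/2$. Each edge is \emph{refreshed} at the times of an independent Poisson process of rate $\mu$, and a refresh makes it open with probability $p$ and closed otherwise. The configuration at time $t$ is $\eta_t\in\{0,1\}^E$, and the product measure $\pi_p$ is stationary. At rate 1 the walk $X$ picks one of the $2d$ edges at its position uniformly, and crosses it if it is open. Whatever the environment $\eta=(\eta_t)_{t\ge0}$ does, the walk preserves the uniform distribution $\pi$.

Our notation follows \cite{PSSexit}. The law of the environment started from $\eta_0$ is $\cP_{\eta_0}$, with expectation $\E_{\eta_0}$. The \emph{quenched} law of the walk started from $x$, given all of $\eta$, is $\Pb_{x,\eta}$. The \emph{annealed} law of walk and environment together is $\Pb_{x,\eta_0}$, or $\Pb_{x,\pi_p}$ if $\eta_0$ has law $\pi_p$. Set
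\[
\Delta_x(t)=\tv{\Pb_{x,\eta}(X_t=\cdot)-\pi},\qquad
\tmix(\eps,x,\eta)=\inf\{t\ge0:\Delta_x(t)\le\eps\}.
\]
With $\tau_A$ the hitting time of $A\subseteq\Z_n^d$, the quenched mixing and exit times are
\[
\tmix(\eps,\eta)=\max_x\,\tmix(\eps,x,\eta),\qquad
\texit(\eta)=\max_x\,\max_{|A|\ge n^d/2}\E_{x,\eta}[\tau_A].
\]
The annealed mixing times $\tmix(\eps,\eta_0)$ and $\tmix(\eps,\pi_p)$ are defined in the same way from $\Pb_{x,\eta_0}$ and $\Pb_{x,\pi_p}$. As usual, $p_c$ and $\theta(p)$ are the critical probability and the percolation probability of $\Z^d$.

We first recall what is known. Peres, Stauffer and Steif \cite{PSS} introduced the model and proved that $\tmix(\eps,\pi_p)$ has order $n^2/\mu$ when $p<p_c$. For all $p$ and large $n$ they showed that
\begin{equation}\label{eq:oldlower}
\tmix(\eps,\pi_p)\ge cn^2\ \text{ if }\eps<1,\qquad
\tmix(\eps,\pi_p)\ge c/\mu\ \text{ if }\eps<1-\theta(p),
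\end{equation}
where $c=c(d,p,\eps)>0$. They conjectured that $n^2+1/\mu$ is the true order for $p>p_c$. The quenched problem was taken up by Peres, Sousi and Steif in two papers.

\begin{theorem}[\cite{PSSexit}]\label{thm:old1}
For $d\ge1$ and $\delta>0$ there is $C=C(d,\delta)$ such that for all $p\ge\delta$, all $\eta_0$, $x$, $\eps$, and all $A$ with $|A|\ge n^d/2$, each of the bounds
\[
\max_y\E_{y,\eta}[\tau_A]\le\frac{Cn^2\log(n/\eps)}{\mu},\qquad
\tmix(\eps,x,\eta)\le\frac{Cn^2\log(1/\eps)}{\mu^4}
\]
holds with $\cP_{\eta_0}$-probability at least $1-\eps$.
\end{theorem}

\begin{theorem}[\cite{PSSsuper}]\label{thm:old2}
If $p\in(p_c,1)$ and $\theta(p)>1/2$, there is $a=a(d,p)$ such that for large $n$ and all $\eta_0$ we have $\tmix(n^{-3d},\eta)\le(\log n)^a(n^2+1/\mu)$ with $\cP_{\eta_0}$-probability at least $1-n^{-d}$.
\end{theorem}

For general $p>p_c$, the paper \cite{PSSsuper} gives a bound of the same form for mixing at a randomised stopping time. Hermon and Sousi \cite{HS} proved an annealed mixing bound of order $n^2/(p\mu)$ for all $p$, and noted a quenched bound of order $n^2\log n/(p\mu)$. On $\Z^d$, Gu, Jiang, Peres, Shi, Wu and Yang \cite{GJPSWY} showed that for $p>p_c$ the diffusion constant stays bounded away from zero as $\mu\to0$, and Zuo and Peres \cite{ZP} found its order for all $p$ and $\mu$ when $d\ge11$.

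Our first result improves both parts of Theorem~\ref{thm:old1}.

\begin{theorem}\label{thm:allp}
For all $d\ge1$ there exists $C=C(d)$ such that for all $p\in(0,1]$, all $n$, all $\mu\le1/2$, all $\eps\in(0,1/2]$ and all $\eta_0$,
\[
\cP_{\eta_0}\left(\max\{\texit(\eta),\tmix(\eps,\eta)\}>\frac{Cn^2\log(1/\eps)}{p\mu}\right)\le\eps.
\]
\end{theorem}

For fixed $p<p_c$ this matches the lower bound on the quenched mixing time in \cite[Proposition~1.5]{PSSexit}. Our main result covers the whole supercritical phase.

\begin{theorem}\label{thm:super}
For all $d\ge2$ and $p\in(p_c,1)$ there exists $C=C(d,p)$ such that for all $n$, all $\mu\le1/2$, all $\eps\in(0,1/2]$, all $\eta_0$ and all $x$,
\begin{align}
&\cP_{\eta_0}\left(\tmix(\eps,x,\eta)>C\Big(n^2+\frac1\mu\Big)\log\frac1\eps\right)\le\eps,\label{eq:main1}\\
&\cP_{\eta_0}\left(\max\{\texit(\eta),\tmix(\eps,\eta)\}>C\Big(n^2\log\frac1\eps+\frac1\mu\log\frac n\eps\Big)\right)\le\eps.\label{eq:main2}
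\end{align}
Moreover, $\E_{x,\eta_0}[\tau_A]\le C(n^2+1/\mu)$ whenever $|A|\ge n^d/2$.
\end{theorem}

The conjecture of \cite{PSS} follows, and so does the order of the mixing time of the full system.

\begin{corollary}\label{cor:conj}
Fix $d\ge2$, $p\in(p_c,1)$ and $0<\eps<1-\theta(p)$. Uniformly in large $n$ and in $\mu\le1/2$,
\[
\tmix(\eps,\pi_p)\asymp n^2+\frac1\mu,
\]
and the upper bound also holds for $\max_{\eta_0}\tmix(\eps,\eta_0)$. The total variation mixing time of the Markov chain $(X_t,\eta_t)$ has order $n^2+(\log n)/\mu$.
\end{corollary}

The logarithm in \eqref{eq:main2} is needed, because the walk may start at a vertex that stays isolated for an unusually long time.

\begin{proposition}\label{prop:lower}
For all $d\ge1$ there exists $c=c(d)>0$ such that for fixed $p<1$, with $\eta_0$ distributed as $\pi_p$,
\[
\min\{\texit(\eta),\tmix(1/4,\eta)\}\ge c\Big(n^2+\frac{\log n}{\mu}\Big)
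\]
with probability tending to $1$ as $n\to\infty$, uniformly in $\mu$.
\end{proposition}

We do not determine these times at $p=p_c$. There Theorem~\ref{thm:allp} applies, but in view of \cite{GJPSWY,ZP} it is not expected to be sharp.

As in \cite{PSSsuper}, the proof of Theorem~\ref{thm:super} shows that the quenched law spreads quickly as long as the walk spends enough time in the giant cluster. The difficulty is that the walk and the environment are dependent. In time $1/\mu$ the walk can visit many places, and it might tend to end up in atypical ones. The main new step, Proposition~\ref{prop:rare}, rules this out uniformly in $n$, $\mu$ and $\eta_0$.

Section~\ref{sec:setup} states a general criterion for quenched mixing. Section~\ref{sec:rw} derives the results above from it and from Proposition~\ref{prop:good}, which is proved in Sections~\ref{sec:rare} and~\ref{sec:giant}. The criterion is proved in Section~\ref{sec:levels}.

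\section{General setup}\label{sec:setup}

Distances $|x-y|$, diameters and balls $B(x,r)$ refer to the $\ell^\infty$ metric on the torus. An edge is \emph{in} a set if both its endpoints are, and it \emph{touches} the set if at least one is. Norms of functions on $\Z_n^d$ are taken with respect to counting measure. For $f:\Z_n^d\to\R$, an edge $e=xy$ and $\xi\in\{0,1\}^E$, put
\[
|\nabla f(e)|=|f(x)-f(y)|,\qquad
\cE_\xi(f)=\sum_{e\in E}\xi(e)|\nabla f(e)|^2,\qquad
\cE(f)=\sum_{e\in E}|\nabla f(e)|^2 .
\]
Positive constants $c,C$ may change from line to line and never depend on $n$, $\mu$ or $\eta_0$.

Let $P_{s,t}$ be the quenched transition matrix of the walk from time $s$ to time $t$. It is doubly stochastic. Given $f_0$, the row vector $f_t=f_0P_{0,t}$ solves
\begin{equation}\label{eq:heat}
\partial_tf_t(x)=\frac1{2d}\sum_{y\sim x}\eta_t(xy)\big(f_t(y)-f_t(x)\big).
\end{equation}
For convex $\Phi$, Jensen's inequality gives
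\begin{equation}\label{eq:jensen}
\Phi(f_t(z))\le\sum_y\Phi(f_s(y))P_{s,t}(y,z),\qquad s\le t,
\end{equation}
so $\sum_z\Phi(f_t(z))$ is non-increasing in $t$. If $\Phi$ is also continuously differentiable, then
\begin{equation}\label{eq:diss}
-\frac{d}{dt}\sum_z\Phi(f_t(z))=\frac1{2d}\sum_{xy\in E}\eta_t(xy)\big(f_t(x)-f_t(y)\big)\big(\Phi'(f_t(x))-\Phi'(f_t(y))\big).
\end{equation}
In particular $-\frac d{dt}\|f_t\|_2^2=\cE_{\eta_t}(f_t)/d$.

We measure the spread of the quenched law by its mass above a level $a$,
\[
m_{s,t}(x,a)=\sum_y\big(P_{s,t}(x,y)-a\big)_+ .
\]
This is non-increasing in $t$, and $m_{0,t}(x,n^{-d})=\Delta_x(t)$.

\begin{theorem}\label{thm:general}
Let $\alpha>0$, $\beta\ge0$, $\Lambda\ge1$ and $t_*=\alpha n^2+\beta$. Suppose that for all $\eta_0$:
\begin{itemize}
\item[\rm(H1)] $\E_{\eta_0}[m_{0,t}(x,a)]\le1/2$ for all $x$, all $a\ge\Lambda n^{-d}$ and $t=\alpha a^{-2/d}+\beta$;
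\item[\rm(H2)] $\E_{\eta_0}\|fP_{0,t_*}\|_2^2\le\frac14\|f\|_2^2$ for all $f$ with $\sum_xf(x)=0$.
\end{itemize}
Then there exists $C=C(d,\Lambda)$ such that for all $\eta_0$, all $x$ and all $\eps\in(0,1/2]$,
\begin{align}
&\E_{\eta_0}[\Delta_x(t)]\le\eps^2\quad\text{for all }t\ge Ct_*\log(1/\eps),\label{eq:gen1}\\
&\cP_{\eta_0}\Big(\max\{\texit(\eta),\tmix(\eps,\eta)\}>C\big(t_*\log(1/\eps)+\beta\log n\big)\Big)\le\eps.\label{eq:gen2}
\end{align}
\end{theorem}

\section{Random walk on dynamical percolation}\label{sec:rw}

In this section we verify (H1) and (H2). The first lemma says that every edge, open or not, dissipates on average like a conductance of order at least $p\mu$. Similar comparisons with time-averaged conductances are used by Mourrat and Otto \cite{MO} and by Biskup and Rodriguez \cite{BR}.

\begin{lemma}\label{lem:edge}
There exists $c=c(d)>0$ such that for all $p$, all $\eta_0$ and all $f_0$,
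\[
\|f_0\|_2^2-\E_{\eta_0}\|f_1\|_2^2\ge c\,p\mu\,\cE(f_0).
\]
\end{lemma}

\begin{proof}[\bf Proof]
For $e=xy$ let $D_e=\int_0^1\sum_{e'}\eta_t(e')|\nabla f_t(e')|^2\,dt$, where $e'$ ranges over the edges touching $\{x,y\}$. By \eqref{eq:heat} and Cauchy--Schwarz, $|f_t(x)-f_0(x)|^2\le D_e$ for $t\le1$, and likewise at $y$. Hence
\[
|\nabla f_0(e)|^2\le3|\nabla f_t(e)|^2+6D_e.
\]
If $e$ is open throughout $[1/2,1]$, averaging over this interval gives $|\nabla f_0(e)|^2\le12D_e$. That event has probability at least $p(1-e^{-\mu/2})e^{-\mu/2}\ge p\mu/4$, so $\E_{\eta_0}[D_e]\ge p\mu|\nabla f_0(e)|^2/48$. Now sum over $e$ and use
\[
\sum_eD_e\le4d\int_0^1\cE_{\eta_t}(f_t)\,dt=4d^2\big(\|f_0\|_2^2-\|f_1\|_2^2\big).\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:allp}]
Functions with zero sum on $\Z_n^d$ satisfy the Poincar\'e and Nash inequalities
\[
\|f\|_2^2\le Cn^2\cE(f),\qquad \|f\|_2^{2+4/d}\le C\cE(f)\|f\|_1^{4/d},
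\]
with $C=C(d)$; see \cite{DSC}. The first of these, Lemma~\ref{lem:edge} and the Markov property give (H2) for any $t_*\ge Cn^2/(p\mu)$.

Next take $f_0=\1_{\{x\}}-n^{-d}$ and $u_k=\E_{\eta_0}\|f_k\|_2^2$. Since $\|f_k\|_1\le2$, the Nash inequality, Lemma~\ref{lem:edge} and Jensen's inequality give $u_{k+1}\le u_k-cp\mu\,u_k^{1+2/d}$. Therefore $u_k\le C(p\mu k)^{-d/2}$. As $(v-a)_+\le v^2/(4a)$,
\[
\E_{\eta_0}[m_{0,k}(x,a)]\le\frac{n^{-d}+u_k}{4a}\le\frac12
\qquad\text{if } n^{-d}\le a\le1\text{ and }k\ge\frac{Ca^{-2/d}}{p\mu}.
\]
For $a\ge1$ there is nothing to prove. So Theorem~\ref{thm:general} applies with $\alpha=C/(p\mu)$, $\beta=0$ and $\Lambda=1$.
\end{proof}

We turn to the supercritical case. The set $\cG(\xi)$ in the next proposition is a well connected part of the giant cluster.

\begin{proposition}\label{prop:good}
Let $d\ge2$ and $p\in(p_c,1)$. There exist $K\ge1$, $c_0>0$, $C_0$ and $n_0$, depending only on $d$ and $p$, and for each $n\ge n_0$ a map $\xi\mapsto\cG(\xi)\subseteq\Z_n^d$ on $\{0,1\}^E$, with the following properties.
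\begin{itemize}
\item[\rm(a)] If $g$ is supported on at most $v\le c_0n^d$ vertices, then $\sum_{z\in\cG(\xi)}g(z)^2\le C_0v^{2/d}\cE_\xi(g)$.
\item[\rm(b)] If $\sum_zg(z)=0$, then $\sum_{z\in\cG(\xi)}g(z)^2\le C_0\big(n^2\cE_\xi(g)+\cE(g)\big)$.
\item[\rm(c)] With $T=K/\mu$, we have $\int_0^T\Pb_{x,\eta_0}(X_t\in\cG(\eta_t))\,dt\ge c_0T$ for all $x$, $\eta_0$ and $\mu\le1/2$.
\end{itemize}
\end{proposition}

The next lemma turns the annealed statement (c) into a contraction for the quenched law. It does the job of the Diaconis--Fill coupling in \cite{PSSsuper}.

\begin{lemma}\label{lem:contract}
In the setting of Proposition~\ref{prop:good}, let $\Phi\ge0$ be convex and let $F(t)=\E_{\eta_0}\sum_z\Phi(f_t(z))$. Suppose that for some $s>0$,
\begin{equation}\label{eq:hyp}
\E_{\eta_0}\int_0^T\sum_{z\in\cG(\eta_t)}\Phi(f_t(z))\,dt\le s\,\big(F(0)-F(2T)\big).
\end{equation}
Then $F(2T)\le\big(1-\frac{c_0T}{s+T}\big)F(0)$.
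\end{lemma}

\begin{proof}[\bf Proof]
Let $D=F(0)-F(2T)$ and $t\le T$. By \eqref{eq:jensen}, the numbers $\sum_y\Phi(f_0(y))P_{0,t}(y,z)-\Phi(f_t(z))$ are non-negative. Their sum over all $z$ has expectation $F(0)-F(t)\le D$. Summing only over $z\in\cG(\eta_t)$, we get
\[
\E_{\eta_0}\sum_{z\in\cG(\eta_t)}\Phi(f_t(z))\ge\sum_y\Phi(f_0(y))\,\Pb_{y,\eta_0}(X_t\in\cG(\eta_t))-D.
\]
Integrating over $[0,T]$ and using (c) gives $sD\ge c_0TF(0)-TD$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:super}]
We show that (H1) and (H2) hold with $\alpha=C$, $\beta=C/\mu$ and $\Lambda=2/c_0$, where constants depend on $d$ and $p$. For $n<n_0$ this is contained in the proof of Theorem~\ref{thm:allp}, since the times obtained there are at most $Cn_0^2/\mu$. So let $n\ge n_0$.

For (H2), take $\Phi(u)=u^2$ and $f_0$ with zero sum. By \eqref{eq:diss},
\[
\E_{\eta_0}\int_0^T\cE_{\eta_t}(f_t)\,dt\le d\,\big(F(0)-F(2T)\big).
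\]
By Lemma~\ref{lem:edge} applied at time $t$, and since $T\ge1$,
\[
\E_{\eta_0}\int_0^T\cE(f_t)\,dt\le\frac C\mu\int_0^T\big(F(t)-F(t+1)\big)\,dt\le\frac C\mu\big(F(0)-F(2T)\big).
\]
So (b) gives \eqref{eq:hyp} with $s=C(n^2+1/\mu)$. This holds for every $\eta_0$ and every $f_0$ with zero sum, so Lemma~\ref{lem:contract} can be iterated by the Markov property. This proves (H2).

For (H1), let $a\ge n^{-d}/c_0$ and let $f_0$ be a probability vector. Define a convex function by
\[
\Phi(u)=0\ \text{ for }u\le a,\qquad \Phi'(u)=1-(a/u)^{2/d}\ \text{ for }u\ge a.
\]
We use dyadic truncations, as in \cite{BCLS}. For $j\ge0$ let $\lambda_j=2^ja$ and $\varphi_j(u)=\min\{(u-\lambda_j)_+,\lambda_j\}$. On $(\lambda_j,\lambda_{j+1})$ we have $\Phi''\ge ca^{2/d}\lambda_j^{-1-2/d}$. Since $|u-v|\ge|\varphi_j(u)-\varphi_j(v)|$, it follows that
\begin{equation}\label{eq:trunc1}
(u-v)\big(\Phi'(u)-\Phi'(v)\big)\ge ca^{2/d}\sum_{j\ge0}\lambda_j^{-1-2/d}\big(\varphi_j(u)-\varphi_j(v)\big)^2.
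\end{equation}
Also $\Phi(u)\le(u-a)^2/a$ on $[a,2a]$, and $\Phi(u)\le u\le4\lambda_j$ on $[\lambda_{j+1},\lambda_{j+2}]$, where $\varphi_j=\lambda_j$. Hence
\begin{equation}\label{eq:trunc2}
\Phi(u)\le4\sum_{j\ge0}\varphi_j(u)^2/\lambda_j.
\end{equation}
The function $\varphi_j\circ f_t$ is supported on at most $1/\lambda_j\le c_0n^d$ vertices. Using \eqref{eq:diss}, \eqref{eq:trunc1}, (a) and \eqref{eq:trunc2} in this order,
\[
-\frac d{dt}\sum_z\Phi(f_t(z))\ge ca^{2/d}\sum_{j\ge0}\lambda_j^{-1-2/d}\cE_{\eta_t}(\varphi_j\circ f_t)\ge ca^{2/d}\sum_{z\in\cG(\eta_t)}\Phi(f_t(z)).
\]
Thus \eqref{eq:hyp} holds with $s=Ca^{-2/d}$, for every $\eta_0$ and every probability vector $f_0$. Start from $f_0=\1_{\{x\}}$, for which $F(0)\le1$, and iterate Lemma~\ref{lem:contract}. We get $F(t)\le\frac12(1-2^{-2/d})$ for $t\ge C(a^{-2/d}+1/\mu)$. As $\Phi(u)\ge(1-2^{-2/d})(u-2a)_+$, this is (H1) at level $2a$.

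Now \eqref{eq:main2} is \eqref{eq:gen2}, and \eqref{eq:main1} follows from \eqref{eq:gen1} and Markov's inequality. Finally, \eqref{eq:gen1} with $\eps=1/2$ gives $\Pb_{x,\eta_0}(\tau_A\le C(n^2+1/\mu))\ge1/4$ for all $x$ and $\eta_0$. The bound on $\E_{x,\eta_0}[\tau_A]$ follows from the Markov property of $(X_t,\eta_t)$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:conj}]
Under $\Pb_{x,\eta_0}$, the law of $(X_t,\eta_t)$ is within total variation distance $\E_{\eta_0}[\Delta_x(t)]$ of the product of $\pi$ and the law of $\eta_t$. The law of $\eta_t$ is within $dn^de^{-\mu t}$ of $\pi_p$. So all the upper bounds follow from \eqref{eq:gen1} with $t_*=C(n^2+1/\mu)$.

The lower bounds follow from \eqref{eq:oldlower}, apart from the term $(\log n)/\mu$ for the full system. For that term, start with all edges closed. At time $(\log n)/(4\mu)$ the mean number of open edges is $dpn^{d-1/4}$ below its stationary value, while its standard deviation is $O(n^{d/2})$.
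\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:lower}]
Take $\lfloor n/2\rfloor^d$ pairwise non-adjacent vertices. Independently, each is isolated throughout $[0,(\log n)/(4\mu)]$ with probability at least $(1-p)^{2d}n^{-d/2}$. With probability tending to 1 this happens for one of them, and then both times are at least $(\log n)/(4\mu)$.

The bound $cn^2$ holds in every environment. By \eqref{eq:heat} and the inequality $u(v-u)\le v^2/4$, we have $\frac d{dt}\|f_t-f_0\|_2^2\le\cE(f_0)/(4d)$, so
\begin{equation}\label{eq:slow}
\|f_t-f_0\|_2^2\le t\,\cE(f_0).
\end{equation}
For $f_0(x)=\cos(2\pi x_1/n)$ and $t\le cn^2$ this gives $\|f_t\|_1>\frac12\|f_0\|_1$. As $f_0$ has zero sum, $\|f_t\|_1\le2\|f_0\|_1\max_x\Delta_x(t)$. Hence $\tmix(1/4,\eta)\ge cn^2$.

Next let $A=\{x:\lfloor n/2\rfloor\le x_1<n\}$ and let $f_0$ be the distance to $A$, so that $\cE(f_0)\le n^d$ and $\|f_0\|_2^2\ge cn^{d+2}$. Since $f_0$ vanishes on $A$, the same computation gives \eqref{eq:slow} for $f_t(y)=\sum_xf_0(x)\Pb_{x,\eta}(X_t=y,\tau_A>t)$. For $t=c'n^2$ with $c'$ small we get $\|f_t\|_2\ge\frac12\|f_0\|_2$. As $0\le f_t\le n$, this gives $\|f_t\|_1\ge cn^{d+1}$, and so $\max_x\Pb_{x,\eta}(\tau_A>t)\ge c$.
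\end{proof}

\section{Rare configurations}\label{sec:rare}

In this section we show that a local event which is very unlikely at every fixed vertex is also unlikely at the position of the walk. Supercriticality plays no role here.

Set $\kappa=4(4d+8)(3d+3)$ and $M=\kappa(d+2)^2$. A family $(\cA_z)_{z\in\Z_n^d}$ of subsets of $\{0,1\}^E$ has \emph{range} $r$ if each $\cA_z$ depends only on the edges in $B(z,r)$. It is \emph{$(r,t)$-rare} if it has range $r$ and
\[
\cP_\xi(\eta_{t/2}\in\cA_z)\le r^{-M}\qquad\text{for all }z\text{ and all }\xi\in\{0,1\}^E.
\]

\begin{proposition}\label{prop:rare}
For all $d\ge1$, $p\in(0,1)$ and $K\ge1$ there exists $r_0=r_0(d,p,K)$ such that the following holds for all $n$, $\mu$, $x$ and $\eta_0$. If $r\ge r_0$ is an integer, $1/r\le\mu t\le K$ and $(\cA_z)$ is $(r,t)$-rare, then
\[
\Pb_{x,\eta_0}(\eta_t\in\cA_{X_t})\le1/r.
\]
\end{proposition}

The idea is that a walk in a cluster of size $w$ soon spreads over about $w$ vertices. After that its quenched chance of being at any given vertex is $O(1/w)$. The trivial bound on the rate at which the walk is cut off into a cluster of size $w$ is $O(\mu w)$, which exactly cancels this gain. The next lemma improves $w$ to about $\sqrt w$.

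The first moment bound in the lemma is the martingale argument of Aizenman, Kesten and Newman \cite{AKN}, with a ghost field as in Hutchcroft \cite{Hut}; compare also \cite{OS}. The higher moments use Menshikov's decomposition at pivotal edges, see \cite[Section~5.2]{Grimmett}.

\begin{lemma}\label{lem:pivotal}
Consider a finite graph with degrees at most $2d$ and a vertex $x$. Independently, let each edge $e$ be open with probability $p_e\le1-\delta$ and each vertex be green with probability $h\in(0,1)$. Let $H$ be the event that the open cluster of $x$ contains a green vertex, and let $Z$ be the number of open edges that are pivotal for $H$. Then for all $k\ge1$,
\[
\E\binom Zk\le\lambda^k,\qquad\text{where }\lambda=\sqrt{2d/(h\delta)}.
\]
In particular $(\E[Z^k])^{1/k}\le C_k\lambda$, where $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}[\bf Proof]
Write $\xi$ for the edge configuration. Explore the cluster of $x$ one vertex at a time: reveal the colour of the vertex, stop if it is green, and otherwise reveal its edges. If $\nu$ is the number of colours revealed, then $\Pb(H)=h\E[\nu]$. Let $W$ be the sum of $(\xi(e)-p_e)/(1-p_e)$ over the revealed edges. It is a sum of martingale differences, so $\E[W^2]\le2d\,\E[\nu]/\delta=\lambda^2\Pb(H)$.

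For every edge, $\E[\1_H(\xi(e)-p_e)]=p_e(1-p_e)\Pb(e\text{ is pivotal})$. The exploration determines $H$, and given the exploration the unrevealed edges have their original law. Therefore
\begin{equation}\label{eq:firstmoment}
\E[Z]=\sum_e\frac{\E[\1_H(\xi(e)-p_e)]}{1-p_e}=\E[\1_HW]\le\lambda\,\Pb(H).
\end{equation}

On $H$, all self-avoiding open paths from $x$ to a green vertex cross the open pivotal edges in the same order and direction. On $\{Z\ge j\}$, let $(u,v)$ be the $j$th of these edges and let $\cC$ be the cluster of $x$ once this edge is closed. Condition on $\{Z\ge j\}$, on $(u,v)$ and on $\cC$. The graph obtained by deleting $\cC$ then carries the original product measure, conditioned on $v$ being joined to a green vertex, and $Z-j$ is the number of open pivotal edges for that event. Applying \eqref{eq:firstmoment} in this graph gives $\E[(Z-j)_+]\le\lambda\Pb(Z\ge j)$. Multiply by $\binom{j-1}{k-1}$ and sum over $j\ge1$ to get $\E\binom Z{k+1}\le\lambda\E\binom Zk$. The last claim follows since $\lambda\ge1$.
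\end{proof}

Let $N_x(\xi)$ be the number of vertices in the open cluster of $x$ in $\xi$, and let $N_s=N_{X_s}(\eta_s)$. Note that $N_s$ does not change when the walk jumps. Write $\xi^e$ for $\xi$ with the edge $e$ closed. For an integer $w\ge1$, the function $N_x\wedge w$ depends only on the edges in $B(x,w)$. Moreover,
\begin{equation}\label{eq:tree}
N_x(\xi^e)\wedge w\ne N_x(\xi)\wedge w\quad\text{for at most $w$ edges $e$},
\end{equation}
because such an edge belongs to every open tree that contains $x$ and has $N_x(\xi)\wedge w$ vertices.

\begin{proof}[\bf Proof of Proposition~\ref{prop:rare}]
Fix $n$ and $\mu$. Let $q(r)$ be the supremum of $\Pb_{x,\eta_0}(\eta_t\in\cA_{X_t})$ over all $x$, $\eta_0$, all $t$ with $1/r\le\mu t\le K$ and all $(r,t)$-rare families. Throughout, $r$ is large and constants depend only on $d$, $p$ and $K$. Define
\[
U=r^{4d+8},\qquad V=U^{3d+3},\qquad R=V^4=r^\kappa,
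\]
so that $r^{-M}=R^{-(d+2)^2}$. We will prove that
\begin{equation}\label{eq:recursion}
q(r)\le\begin{cases}Cr^{-2}&\text{if }\mu>R^{-d-1},\\ Cr^{-2}\big(1+R\,q(R)\big)&\text{if }\mu\le R^{-d-1}.\end{cases}
\end{equation}
The first case eventually applies along the sequence $r,r^\kappa,r^{\kappa^2},\dots$. So if $r_0\ge2C$, backward induction along this sequence gives $q(r)\le1/r$.

Fix $x$, $\eta_0$, $t$ and $(\cA_z)$ as in the definition of $q(r)$, and write $\Pb=\Pb_{x,\eta_0}$. We regard the refresh times as part of the environment, and let $(\cF_s)$ be the filtration of walk and environment together. Conditioning on $\cF_{t/2}$ and taking a union bound, for $\ell\ge1$ we have
\begin{equation}\label{eq:union}
\Pb\big(\eta_t\in\cA_{X_t},\ |X_t-X_{t/2}|\le\ell\big)\le(3\ell)^dr^{-M}.
\end{equation}
The walk attempts more than $\ell=Kr^2/\mu$ jumps by time $t$ with probability at most $r^{-2}$. With \eqref{eq:union} this proves the first case of \eqref{eq:recursion}. From now on $\mu\le R^{-d-1}$, so in particular $t/2\ge V^2$.

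\medskip\noindent\emph{Step 1: spreading.}
Let $p_s$ be the transition matrix of the walk in a frozen configuration $\xi$. We recall the standard bound
\begin{equation}\label{eq:frozen}
p_{V^2}(y,z)\le\frac{C}{N_y(\xi)\wedge V}.
\end{equation}
To see it, let $f=p_s(y,\cdot)$ and $u=\|f\|_2^2$, and suppose $u\ge4/N_y(\xi)$. Then $\max f\ge u$, and fewer than $2/u$ vertices have $f>u/2$. So $f$ drops by at least $u/2$ along an open path with at most $2/u$ edges, and $\cE_\xi(f)\ge u^3/8$. By \eqref{eq:diss}, $\|p_s(y,\cdot)\|_2^2\le\max\{4/N_y(\xi),Cs^{-1/2}\}$ for all $s$. Symmetry of $p_s$ and Cauchy--Schwarz now give \eqref{eq:frozen}.

Call $(y,s)$ \emph{quiet} if no edge touching $B(y,V^3)$ is refreshed during $(s,s+V^2]$. The walk attempts more than $V^3$ jumps in this interval with probability at most $1/V$. So by \eqref{eq:frozen} and double stochasticity, if $(y,s)$ is quiet then
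\[
P_{s,s'}(y,z)\le\frac{C}{N_y(\eta_s)\wedge V}\qquad\text{for all }z\text{ and all }s'\ge s+V^2.
\]
For a stopping time $\sigma$, the conditional probability given $\cF_\sigma$ that $(X_\sigma,\sigma)$ is not quiet is at most $C\mu V^{3d+2}\le C/V$.

Let $D\subseteq\Z_n^d$ be any function of the whole environment, let $s$ be deterministic and let $b\ge1$. We claim that on $\{\sigma\le s-V^2\}$,
\begin{equation}\label{eq:spread}
\Pb\big(X_s\in D,\ |D\cap B(X_s,R/2)|\le b,\ |X_s-X_\sigma|\le V^3\ \big|\ \cF_\sigma\big)\le\frac{Cb}{N_\sigma\wedge V}.
\end{equation}
Indeed, on the event in question the set $D\cap B(X_\sigma,V^3)$ contains $X_s$ and has at most $b$ points. This set is determined by $X_\sigma$ and the environment. So \eqref{eq:spread} follows by conditioning further on the whole environment, using the strong Markov property of the quenched walk and the two bounds above.

\medskip\noindent\emph{Step 2: sparse sets.}
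Let $s\in[t/2,t]$, so that $1/R\le\mu s\le K$. Suppose that $(\cB_z)$ has range $\ell\in[1,R/2]$ and
\begin{equation}\label{eq:sparse}
\cP_\xi(\eta_{s/2}\in\cB_z)\le R^{-d-1}\qquad\text{for all }z\text{ and }\xi.
\end{equation}
Put $D=\{z:\eta_s\in\cB_z\}$ and $b=2M(4\ell+1)^d$. Among more than $b$ vertices one can find $2M$ at mutual distances greater than $2\ell$, and their events $\cB_z$ are independent under any product measure. So for every $\xi$ and $y$, the $\cP_\xi$-probability that $\eta_{s/2}\in\cB_z$ for more than $b$ vertices $z\in B(y,R/2)$ is at most $(2^d/R)^{2M}\le R^{-M}$. These events, indexed by $y$, therefore form an $(R,s)$-rare family, and
\begin{equation}\label{eq:crowd}
\Pb\big(|D\cap B(X_s,R/2)|>b\big)\le q(R).
\end{equation}
Now take $\sigma=s-V^2$. If $(X_\sigma,\sigma)$ is quiet and $N_\sigma\le V$, then $N_s=N_\sigma\le V$. Also $\Pb(|X_s-X_\sigma|>V^3)\le1/V$. So \eqref{eq:spread} and \eqref{eq:crowd} give
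\begin{equation}\label{eq:large}
\Pb(\eta_s\in\cB_{X_s},\ N_s>V)\le q(R)+C\ell^d/V.
\end{equation}
Both bounds apply to $(\cA_z)$, with $s=t$ and $\ell=r$.

\medskip\noindent\emph{Step 3: decomposition of the trajectory.}
Let $S_0=t/2$, and for $i\ge0$ let
\[
T_i=\inf\{s\ge S_i:N_s\ge2V\},\quad S_{i+1}=\inf\{s\ge T_i:N_s\le V\},\quad \sigma_i=\inf\{s\ge S_i:N_s\ge U\}.
\]
Let $G$ be the event that the following both hold.
\begin{itemize}
\item For $w=U$ and for $w=2V$, there are at most $r^2w$ times $s\le t$ at which $N_{s-}<w$ and an edge touching the cluster of the walk is refreshed.
\item At no time $s\in[t-V^2,t]$ is an edge in $B(X_s,2V)$ refreshed.
\end{itemize}
The number of times in the first item has mean at most $2dKw$, and the second item fails with probability at most $C\mu V^{d+2}$. Hence $\Pb(G^c)\le Cr^{-2}$.

On $G$, the walk moves by at most $w(r^2w+1)$ during any subinterval of $[0,t]$ on which $N<w$. This is at most $U^3$ for $w=U$ and at most $V^3$ for $w=2V$. Also, for $i\ge1$ the value of $N\wedge2V$ changes at time $\sigma_i$. So on $G$, if $i\ge1$ and $\sigma_i\le t$, then $\sigma_i\le t-V^2$.

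If $N_t\le V$, then $t\in[S_i,T_i)$ for some $i\ge0$. So at least one of the following occurs:
\begin{align*}
H_1&=\{N_t>V\},& H_3&=\{\sigma_i\le t<T_i\text{ for some }i\ge1\},\\
H_2&=\{t<T_0\},& H_4&=\{S_i\le t<\sigma_i\text{ for some }i\ge1\}.
\end{align*}
Let $q_j=\Pb(\{\eta_t\in\cA_{X_t}\}\cap G\cap H_j)$. By \eqref{eq:large}, and by \eqref{eq:union} with $\ell=V^3$,
\begin{equation}\label{eq:q12}
q_1+q_2\le q(R)+Cr^{-2}.
\end{equation}

\medskip\noindent\emph{Step 4: the bound on $q_3$.}
For $i\ge1$ we have $N_{\sigma_i}\wedge V\ge N_{S_i}\vee U$. Apply \eqref{eq:crowd} once and \eqref{eq:spread} at each $\sigma_i$, with $s=t$ and $D=\{z:\eta_t\in\cA_z\}$. This gives
\begin{equation}\label{eq:q3a}
q_3\le q(R)+Cr^d\,\E\sum_{i\ge1}\frac{\1(S_i\le t)}{N_{S_i}\vee U}.
\end{equation}
To bound the sum, consider the decreasing function $g(k)=\int_0^{1/U}(1-h)^k\,dh$. If $k\le V$ and $w=k\vee U$, then
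\[
g(k)-g(2V)\ge\int_{1/(2w)}^{1/w}(1-h)^w\big(1-(1-h)^V\big)\,dh\ge\frac cw.
\]
So the process $g(N_s\wedge2V)$ increases by at least $c/(N_{S_i}\vee U)$ between $T_{i-1}$ and $S_i$. It jumps upwards only when an edge closes, and each open edge closes at rate at most $\mu$. Therefore
\begin{equation}\label{eq:q3b}
\E\sum_{i\ge1}\frac{\1(S_i\le t)}{N_{S_i}\vee U}\le C\mu\int_{t/2}^t\E[J_{X_s}(\eta_s)]\,ds,
\end{equation}
where
\[
J_z(\xi)=\sum_e\Big(g\big(N_z(\xi^e)\wedge2V\big)-g\big(N_z(\xi)\wedge2V\big)\Big).
\]
The function $J_z$ depends only on the edges in $B(z,2V)$, and $J_z\le2V$ by \eqref{eq:tree}.

Removing the truncation at $2V$ can only increase each term of $J_z$. Moreover, $(1-h)^{N_z(\xi^e)}-(1-h)^{N_z(\xi)}$ is the conditional probability, given $\xi$, that $e$ is open and pivotal in the setting of Lemma~\ref{lem:pivotal}. Writing $Z_h$ for the variable of that lemma at the vertex $z$, we obtain
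\[
J_z(\xi)\le\int_0^{1/U}\E[Z_h\mid\xi]\,dh.
\]
Let $s\in[t/2,t]$, and let $\xi$ have the law of $\eta_{s/2}$ from an arbitrary initial configuration. This is a product measure in which each edge is closed with probability at least
\begin{equation}\label{eq:delta}
\delta=(1-p)(1-e^{-\mu s/2})\ge c/r.
\end{equation}
By Lemma~\ref{lem:pivotal} and the inequalities of Minkowski and Jensen, for every $k\ge1$,
\[
\big(\E[J_z(\xi)^k]\big)^{1/k}\le CC_k\int_0^{1/U}\sqrt{r/h}\,dh\le CC_kU^{-1/3}.
\]
Take $k$ large, depending only on $d$. By Markov's inequality, the family $(\{J_z>U^{-1/4}\})_z$ is then $(R,s)$-rare. So $\E[J_{X_s}(\eta_s)]\le U^{-1/4}+2Vq(R)$. Since $r^dU^{-1/4}=r^{-2}$, \eqref{eq:q3a} and \eqref{eq:q3b} give
\begin{equation}\label{eq:q3}
q_3\le Cr^{-2}+Cr^dVq(R).
\end{equation}

\medskip\noindent\emph{Step 5: the bound on $q_4$.}
On the event defining $q_4$, there is a time $s\in(t/2,t]$ at which the closing of one edge takes $N$ from above $V$ to below $U$, and $\eta_t\in\cA_y$ for some $y\in B(X_s,U^3)$. Put
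\[
\psi_{z,s}(\xi)=\cP_\xi\big(\eta_{t-s}\in\cA_y\text{ for some }y\in B(z,U^3)\big).
\]
Bounding $q_4$ by the expected number of such times, we get
\begin{equation}\label{eq:q4a}
q_4\le\mu\int_{t/2}^t\E\bigg[\1(N_s>V)\sum_{e:\,N_{X_s}(\eta_s^e)<U}\psi_{X_s,s}(\eta_s^e)\bigg]ds.
\end{equation}
By \eqref{eq:tree}, when $N_s>V$ the sum has at most $U$ terms, and its edges lie in $B(X_s,U^3)$. For fixed $s$ let
\[
\cB_z=\Big\{\xi:\sum_{e\text{ in }B(z,U^3)}\psi_{z,s}(\xi^e)>r^{-2}\Big\},
\]
a family of range $2U^3$. Again let $\xi$ have the law of $\eta_{s/2}$ from an arbitrary initial configuration. Since $s/2+(t-s)\ge t/2$, the Markov property and the rarity of $(\cA_y)$ give $\E[\psi_{z,s}(\xi)]\le CU^{3d}r^{-M}$. By \eqref{eq:delta}, $\E[\psi_{z,s}(\xi^e)]\le Cr\,\E[\psi_{z,s}(\xi)]$. So $\xi\in\cB_z$ with probability at most $Cr^3U^{6d}r^{-M}\le R^{-d-1}$, which is \eqref{eq:sparse}. The sum in \eqref{eq:q4a} is at most $r^{-2}+U\1(\eta_s\in\cB_{X_s})$, so \eqref{eq:large} yields
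\begin{equation}\label{eq:q4}
q_4\le K\Big(r^{-2}+Uq(R)+\frac{CU^{3d+1}}{V}\Big)\le Cr^{-2}+CUq(R).
\end{equation}

Adding $\Pb(G^c)$, \eqref{eq:q12}, \eqref{eq:q3} and \eqref{eq:q4}, and using $U\le r^dV\le r^{-2}R$, we obtain the second case of \eqref{eq:recursion}.
\end{proof}

\section{The giant cluster}\label{sec:giant}

In this section we prove Proposition~\ref{prop:good}. Fix $d\ge2$ and $p\in(p_c,1)$; constants may depend on both. Choose $K_0\ge1$ such that $p'=p(1-e^{-K_0/2})>p_c$, and put
\[
t_0=K_0/\mu,\qquad K=4K_0,\qquad T=4t_0.
\]
Call a product measure on $\{0,1\}^E$ \emph{admissible} if every edge is open with probability at least $p'$. For $s\ge t_0/2$ and any $\xi$, the law of $\eta_s$ under $\cP_\xi$ is admissible.

We use two facts about Bernoulli bond percolation on $\Z^d$ with parameter $p'>p_c$.
\begin{itemize}
\item[(P1)] With probability $\theta'>0$, the origin lies in an infinite cluster of the half-space $\{x_1\ge0\}$. See \cite{GM} and \cite[Chapter~7]{Grimmett}.
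\item[(P2)] With probability at least $1-Ce^{-c\sqrt r}$, the configuration restricted to $[-r,r]^d$ has exactly one cluster of diameter at least $\sqrt r$, and this cluster joins opposite faces of the box. See \cite[Theorem~3.1]{Pisztora} together with \cite{GM} for $d\ge3$, and \cite[Theorem~5]{PP} for $d=2$.
\end{itemize}

Let $\cD$ be the set of powers of two in $[1,n/20]$. For $r\in\cD$, let $\cU(x,r)$ be the event that $B(x,r)$ contains an open path of diameter at least $r$, and that any two open paths of diameter at least $r$ in $B(x,3r)$ are joined by an open path in $B(x,4r)$.

\begin{lemma}\label{lem:unique}
Under any admissible measure, $\cU(x,r)$ fails with probability at most $Ce^{-c\sqrt r}$.
\end{lemma}

\begin{proof}[\bf Proof]
Couple the configuration $\xi$ with a Bernoulli($p'$) configuration $\omega\le\xi$, independently over the edges. Let $\ell=\lceil2\sqrt r\rceil$, fix $y\in B(x,3r)$, and put $B_j=B(y,j(\ell+1))$ for $0\le j\le r/(\ell+1)$. Let $H_j$ be the event that the $\xi$-cluster of $y$ in $B_j$ reaches the boundary of $B_j$ but contains no $\omega$-open path of diameter at least $\ell$. Then $H_{j+1}\subseteq H_j$.

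Condition on the edges in $B_j$ and suppose that $H_j$ occurs. Choose a boundary vertex $v$ in the cluster and a neighbour $v'\notin B_j$ of $v$. By (P1), with probability at least $p'\theta'$ the edge $vv'$ is open and $v'$ is $\omega$-connected to distance $\ell$ in the half-space facing away from $B_j$. In that case $H_{j+1}$ fails. So $H_j$ has probability at most $(1-p'\theta')^j$.

Take $j$ maximal and sum over $y$. Outside an event of probability $Ce^{-c\sqrt r}$, every open path of diameter at least $r$ in $B(x,3r)$ is joined within $B(x,4r)$ to an $\omega$-open path of diameter at least $\ell$. Now apply (P2) to $\omega$ in $B(x,4r)$ and in $B(x,r)$.
\end{proof}

\begin{lemma}\label{lem:sum}
There exists $C_1$ such that for all $z$ and all $r\ge1$, the event
\[
\cA^r_z=\bigg\{\sum_{x\in B(z,r)}\ \sum_{k\in\cD,\,k\le r}k^{2d}\,\1\big(\cU(x,k)\text{ fails}\big)>C_1r^d\bigg\}
\]
has probability at most $C\exp(-cr^{1/16})$ under any admissible measure.
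\end{lemma}

\begin{proof}[\bf Proof]
By Lemma~\ref{lem:unique}, all terms with $k>r^{1/8}$ vanish outside an event of probability $C\exp(-cr^{1/16})$. Let $Y_x$ be the inner sum restricted to $k\le r^{1/8}$. It has mean at most $C$, is bounded by $2r^{d/4}$, and depends only on the edges in $B(x,4r^{1/8})$. Split $B(z,r)$ into at most $Cr^{d/8}$ classes, within each of which the $Y_x$ are independent. Each class has at most $(3r)^d$ points. By Hoeffding's inequality, the sum over a class exceeds its mean by $r^{7d/8}$ with probability at most $\exp(-cr^{d/4})$. A union bound over the classes finishes the proof.
\end{proof}

Let $L\in\cD$ satisfy $L^d>32^dC_1$. Call $z$ \emph{$L$-regular} in $\xi$ if $\xi\notin\cA_z^r$ for every power of two $r\ge L$. Call $z$ \emph{$L$-good} if in addition $N_z(\xi)\ge(2L)^d$.

\begin{lemma}\label{lem:functional}
Every $L$-good vertex $z$ has $N_z(\xi)\ge n/40$. The set $\cG(\xi)$ of $L$-good vertices satisfies {\rm(a)} and {\rm(b)} of Proposition~\ref{prop:good}, with constants depending only on $d$, $p$ and $L$.
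\end{lemma}

\begin{proof}[\bf Proof]
In this proof constants may depend on $L$, and $r,R$ denote powers of two in $[1,n]$. We may assume that there is an $L$-good vertex $z$.

If $k\in\cD$, $k\ge L$ and $x\in B(z,32k)$, then $\cU(x,k)$ holds, since otherwise $\cA_z^{32k}$ would occur. For $k=\max\cD>n/40$ this covers all $x$. So for every $x$ we can define $\rho_x$ as the least element of $\cD$ such that $\cU(x,k)$ holds for all $k\in\cD$ with $k\ge\rho_x$. We have $\rho_x\le r\vee L$ for $x\in B(z,r)$. Either $\rho_x=1$ or $\cU(x,\rho_x/2)$ fails, so $\xi\notin\cA_z^{r\vee L}$ gives
\begin{equation}\label{eq:rho}
\sum_{x\in B(z,r)}\rho_x^{2d}\le Cr^d.
\end{equation}

For each $x$ choose a vertex $x^*$ on an open path of diameter at least $\rho_x$ in $B(x,\rho_x)$. By induction on $k\in\cD$ with $k\ge\rho_x$, the vertex $x^*$ is joined within $B(x,4k)$ to every open path of diameter at least $k$ in $B(x,3k)$. The step from $k$ to $2k$ uses the path in $B(x,2k)$ supplied by $\cU(x,2k)$. This has two consequences.
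\begin{itemize}
\item If $x\sim y$ and $\rho_x\ge\rho_y$, then $x^*$ and $y^*$ are joined by an open path in $B(x,5\rho_x)$.
\item Since $N_z(\xi)\ge(2L)^d$, the vertex $z$ is connected to distance $L\ge\rho_z$. So it is joined to $z^*$ within $B(z,4L)$, and through $z^*$ to a path of diameter $\max\cD$. This proves $N_z(\xi)\ge n/40$.
\end{itemize}

Let $w_r(y)$ be the number of $x\in B(z,r)$ with $y\in B(x,5\rho_x)$. Expand the square and charge each pair of vertices to the one with the larger radius. By \eqref{eq:rho},
\begin{equation}\label{eq:weights}
\sum_yw_r(y)^2\le2\sum_{x\in B(z,r)}|B(x,10\rho_x)|\,|B(x,5\rho_x)|\le Cr^d.
\end{equation}
Given $g$, put $\tilde g(x)=g(x^*)$ and let $a_r$ be the average of $\tilde g$ over $B(z,r)$. Let $I_r(z)$ be the sum of $\xi(e)|\nabla g(e)|^2$ over the edges in $B(z,6Lr)$. We bound $|\nabla\tilde g(xy)|$ by summing $|\nabla g|$ along the open path from $x^*$ to $y^*$. The $\ell^1$ Poincar\'e inequality for a lattice box, followed by Cauchy--Schwarz and \eqref{eq:weights}, then gives
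\begin{equation}\label{eq:poincare}
\frac1{|B(z,r)|}\sum_{x\in B(z,r)}|\tilde g(x)-a_r|\le Cr^{1-d}\sum_{e\text{ in }B(z,r)}|\nabla\tilde g(e)|\le Cr^{1-d/2}I_r(z)^{1/2}.
\end{equation}
For $r\ge2$ this bounds $|a_{r/2}-a_r|$ up to a constant. For $r=1$, together with the open path from $z$ to $z^*$, it gives $|g(z)-a_1|\le CI_1(z)^{1/2}$. Summing over scales,
\begin{equation}\label{eq:telescope}
|g(z)-a_R|\le C\,\Gamma_R(z),\qquad\text{where }\ \Gamma_R(z)=\sum_{r\le R}r^{1-d/2}I_r(z)^{1/2}.
\end{equation}
By Cauchy--Schwarz, $\Gamma_R(z)^2\le2R\sum_{r\le R}r^{1-d}I_r(z)$. Since $\sum_zI_r(z)\le Cr^d\cE_\xi(g)$, we get
\begin{equation}\label{eq:gamma}
\sum_{z\in\cG(\xi)}\Gamma_R(z)^2\le CR^2\cE_\xi(g).
\end{equation}

For (a) we may assume $v\ge1$. By \eqref{eq:weights}, the number of $x\in B(z,R)$ with $\tilde g(x)\ne0$ is at most $\sum_{y:g(y)\ne0}w_R(y)\le C(vR^d)^{1/2}$. If $v\le c_0n^d$ with $c_0$ small, there is $R\le\min\{Cv^{1/d},n\}$, not depending on $z$, for which this is at most $|B(z,R)|/2$. Then \eqref{eq:poincare} gives $|a_R|\le C\Gamma_R(z)$, and (a) follows from \eqref{eq:telescope} and \eqref{eq:gamma}.

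For (b) take $R\ge n/2$, so that $B(z,R)=\Z_n^d$. Join each $x$ to $x^*$ by a lattice path in $B(x,\rho_x)$, open or not. Since $g$ has zero sum, \eqref{eq:weights} gives
\[
|a_R|\le n^{-d}\sum_x|g(x^*)-g(x)|\le Cn^{-d/2}\cE(g)^{1/2}.
\]
Together with \eqref{eq:telescope} and \eqref{eq:gamma} this proves (b).
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:good}]
By Lemma~\ref{lem:functional}, it remains to choose $L$ so that the $L$-good vertices satisfy (c). Write $\Pb=\Pb_{x,\eta_0}$ and let $n$ be large.

The family $(\cA_z^r)_z$ has range $5r$. By Lemma~\ref{lem:sum} it is $(r^{d+1},t)$-rare for all large $r$ and all $t\in[t_0,T]$. Apply Proposition~\ref{prop:rare} and sum over the powers of two $r\ge L$. We obtain a power of two $L_0\ge2$, with $L_0^d>32^dC_1$, such that
\begin{equation}\label{eq:regular}
\Pb(X_t\text{ is not $L$-regular in }\eta_t)\le2L^{-d-1}\qquad\text{for all }L\ge L_0\text{ in }\cD\text{ and }t\in[t_0,T].
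\end{equation}

We claim that there exists $c_1=c_1(d,p)>0$ such that
\begin{equation}\label{eq:enter}
\Pb\big(N_t\ge n/40\text{ for some }t\in[t_0,3t_0]\big)\ge c_1.
\end{equation}
With probability at least $1/2$, the vertex $X_{t_0}$ is $L_0$-regular. If it is $L_0$-good, then $N_{t_0}\ge n/40$ by Lemma~\ref{lem:functional}. Otherwise its cluster $\cC$ has fewer than $(2L_0)^d$ vertices, and we use half-space percolation as in \cite{PSSsuper}. Let $v\in\cC$ be furthest in the first coordinate direction, and let $v'\notin\cC$ be the next vertex in that direction. With conditional probability bounded below, the first refresh after $t_0$ among the edges touching $\cC$ occurs in $[2t_0,3t_0]$ and opens $vv'$. Until that moment the walk stays in $\cC$. Given this event and the time of the refresh, the edges not touching $\cC$ are independent at that time, and each is open with probability at least $p'$. By (P1), with probability at least $\theta'$ they connect $v'$ to distance $\lfloor n/4\rfloor$. This proves \eqref{eq:enter}.

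Let $w=(2L)^d$ and suppose $n\ge40w$. By \eqref{eq:tree}, from any state with $N\ge w$ the process $N$ drops below $w$ at rate at most $\mu w$. So after the first time in $[t_0,3t_0]$ at which $N\ge w$, it stays at least $w$ for a time $1/(\mu w)\le t_0$ with probability at least $1/e$. With \eqref{eq:regular} and \eqref{eq:enter} this gives
\[
\int_{t_0}^T\Pb(X_t\text{ is $L$-good in }\eta_t)\,dt\ge\frac1\mu\left(\frac{c_1}{e\,(2L)^d}-\frac{2K}{L^{d+1}}\right).
\]
As $c_1$ and $K$ do not depend on $L$, we can fix $L\ge L_0$ so that the bracket is positive. Taking $n_0$ large and decreasing $c_0$ if necessary completes the proof.
\end{proof}

\section{Level sets}\label{sec:levels}

In this section we prove Theorem~\ref{thm:general}. A union bound over starting points would multiply $t_*$ by $\log n$. We avoid this by lowering the level in stages, for all starting points at once.

\begin{lemma}\label{lem:split}
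Assume {\rm(H1)}. Let $a\ge\Lambda n^{-d}$, $s=\alpha a^{-2/d}+\beta$ and $k\ge1$. For each $x$ we can write $P_{0,ks}(x,\cdot)=g_k+h_k$, where $g_k,h_k\ge0$ are determined by the environment up to time $ks$, and
\[
\E_{\eta_0}\|g_k\|_1\le2^{-k},\qquad\|h_k\|_\infty\le ka.
\]
In particular $\E_{\eta_0}[m_{0,ks}(x,ka)]\le2^{-k}$.
\end{lemma}

\begin{proof}[\bf Proof]
Write $Q_i=P_{is,(i+1)s}$. Let $g_0=\1_{\{x\}}$, $h_0=0$ and
\[
g_{i+1}=\sum_yg_i(y)\big(Q_i(y,\cdot)-a\big)_+,\qquad
h_{i+1}=h_iQ_i+\sum_yg_i(y)\big(Q_i(y,\cdot)\wedge a\big).
\]
By (H1) and the Markov property, each step at least halves $\E_{\eta_0}\|g_i\|_1$. Since $Q_i$ is doubly stochastic and $\|g_i\|_1\le1$, each step increases $\|h_i\|_\infty$ by at most $a$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:general}]
Apply Lemma~\ref{lem:split} with $a=\Lambda n^{-d}$, so that $s\le t_*$. If $\bar h_k$ is the average of $h_k$, then $\|h_k-\bar h_k\|_2^2\le\|h_k\|_2^2\le k\Lambda n^{-d}$. By Cauchy--Schwarz,
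\[
2\Delta_x(ks+kt_*)\le2\|g_k\|_1+n^{d/2}\big\|(h_k-\bar h_k)P_{ks,ks+kt_*}\big\|_2.
\]
Using (H2) $k$ times, we get $\E_{\eta_0}[\Delta_x(2kt_*)]\le2^{-k}(1+\sqrt{k\Lambda})$. This proves \eqref{eq:gen1}.

Let $\Theta_t(a)=\E_{\eta_0}[\max_xm_{0,t}(x,a)]$. By convexity, for any levels $a,b$ and any times $t,s$,
\[
m_{0,t+s}(x,a)\le\sum_yP_{0,t}(x,y)\,m_{t,t+s}(y,a)\le m_{0,t}(x,b)+b\sum_ym_{t,t+s}(y,a).
\]
The last sum does not depend on $x$. Hence
\begin{equation}\label{eq:chain}
\Theta_{t+s}(a)\le\Theta_t(b)+bn^d\max_{y,\xi}\E_\xi[m_{0,s}(y,a)].
\end{equation}
For $L\ge2$ and $j\ge0$ put
\[
L_j=L^{2^j},\qquad a_j=L_jn^{-d},\qquad k_j=\lceil3\log_2L_j\rceil,\qquad s_j=k_j\big(\alpha(a_j/k_j)^{-2/d}+\beta\big).
\]
Assume $L$ is large enough, in terms of $\Lambda$, that $L_j/k_j\ge\Lambda$ for all $j$. Lemma~\ref{lem:split} at level $a_j/k_j$ gives $\E_\xi[m_{0,s_j}(y,a_j)]\le L_j^{-3}$. Since $a_{j+1}n^d=L_j^2$, \eqref{eq:chain} gives
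\[
\Theta_{t+s_j}(a_j)\le\Theta_t(a_{j+1})+1/L_j.
\]
Let $J$ be the least index with $a_J\ge1$, so that $\Theta_0(a_J)=0$. Applying the last bound for $j=J-1,\dots,0$, we get $\Theta_u(a_0)\le2/L$, where
\[
u=\sum_{j<J}s_j\le\alpha n^2\sum_{j\ge0}k_j^{1+2/d}L_j^{-2/d}+\beta\sum_{j<J}k_j\le C(\alpha n^2+\beta\log n).
\]
Here $C$ does not depend on $L$, and we used that $L_j<n^d$ for $j<J$. Apply \eqref{eq:chain} once more, with $a=n^{-d}$, $b=a_0$ and $s=Ct_*\log L$. By \eqref{eq:gen1} with $\eps=1/L$, we get $\Theta_{u+s}(n^{-d})\le3/L$. Choosing $L$ to be a large multiple of $\eps^{-2}$, we conclude that
\[
\E_{\eta_0}\big[\max_x\Delta_x(t_1)\big]\le\eps^2/4\quad\text{for all }\eta_0,\qquad\text{where }t_1=C\big(t_*\log(1/\eps)+\beta\log n\big).
\]
In particular $\cP_{\eta_0}(\tmix(\eps,\eta)>t_1)\le\eps/4$.

It remains to bound $\texit$. Call $i\ge1$ \emph{successful} if every row of $P_{(i-1)t_1,it_1}$ is within $1/4$ of $\pi$ in total variation. Given the environment up to time $(i-1)t_1$, this has probability at least $1-\eps^2$. Let $G_i$ be the number of successful indices in $\{1,\dots,i\}$. For all $x$ and all $A$ with $|A|\ge n^d/2$, we have $\Pb_{x,\eta}(\tau_A>it_1)\le(3/4)^{G_i}$. So $\texit(\eta)\le t_1S$, where $S=\sum_{i\ge0}(3/4)^{G_i}$. Now $S\ge4$ and $\E_{\eta_0}[S]\le4/(1-\eps^2)$. Markov's inequality applied to $S-4$ gives $\cP_{\eta_0}(S>12)\le\eps^2\le\eps/2$, and \eqref{eq:gen2} follows.
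\end{proof}

\end{document}
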